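# Asymptotic cones of polycyclic groups and the continuum hypothesis

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the asymptotic cone of a polycyclic group can depend on the ultrafilter. The example is a group $\Gamma$ of upper triangular $3\times 3$ matrices over $\mathbb Z[\sqrt2]$. If the continuum hypothesis fails, then $\Gamma$ has $2^{2^{\aleph_0}}$ pairwise non-homeomorphic asymptotic cones. Together with a theorem of Cornulier, this shows that uniqueness of asymptotic cones for polycyclic groups is equivalent to the continuum hypothesis.

The main step is a rigidity theorem in ZFC. We describe the cones of $\Gamma$ as metric spaces $\mathcal Y(\mathbb F)$ defined over non-Archimedean real closed fields $\mathbb F$, and we determine all homeomorphisms between these spaces. Each of them is algebraic and multiplies distances by a constant. In particular, the topology of $\mathcal Y(\mathbb F)$ determines the field $\mathbb F$.

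## 1 Introduction and main results

Asymptotic cones first appeared in Gromov's proof of the polynomial growth theorem [Gro81]. Van den Dries and Wilkie [DW84] defined a cone $\operatorname{Cone}_\omega(\Gamma)$ for every finitely generated group $\Gamma$, at the price of choosing a non-principal ultrafilter $\omega$ on $\mathbb N$. For nilpotent groups the choice does not matter, by work of Pansu [Pan83]. Gromov asked whether a finitely generated, or finitely presented, group can have two non-homeomorphic cones [Gro93, 2.B₁(c)].

Finitely generated examples were found by Thomas and Velickovic [TV00], and finitely presented ones by Olshanskii and Sapir [OS07], see also [DS05, OO11]. These groups are built to look different at different scales. Kramer, Shelah, Tent and Thomas [KSTT05] found another mechanism. The cone of a uniform lattice in $\operatorname{SL}_3(\mathbb R)$ is an affine building over a real closed field $\mathbb F_\omega$, called the Robinson field. By the topological rigidity theorem of Kleiner and Leeb [KL97], the cone determines this field. The number of Robinson fields in turn depends on the continuum hypothesis (CH).

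We consider Gromov's question for polycyclic groups. Up to finite index, these are the lattices in simply connected solvable Lie groups. The known results point towards uniqueness. Cornulier showed that the dimension of the cone of a connected Lie group does not depend on $\omega$, and that for the group $\operatorname{SOL}$ neither does the bi-Lipschitz type [Cor08]. Under CH he proved uniqueness up to bi-Lipschitz homeomorphism for all connected Lie groups [Cor14, Corollaire 1.9]. Fundamental groups of these cones were studied in [Bur99, CT13, Vel26].

To our knowledge, it has remained open whether polycyclic groups have unique cones in ZFC. The result of [KSTT05] does apply to a solvable Lie group, namely the upper triangular subgroup of $\operatorname{SL}_3(\mathbb R)$. However, this group is not unimodular and has no lattices.

### 1.1 A polycyclic group with many cones

Let $\varepsilon=3+2\sqrt2$ and
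$$
\Gamma=\left\{\begin{pmatrix}\varepsilon^{i}&x&z\\0&1&y\\0&0&\varepsilon^{-j}\end{pmatrix}\colon i,j\in\mathbb Z,\ x,y,z\in\mathbb Z[\sqrt2]\right\}.
$$
This group is polycyclic of Hirsch length $8$. We classify its cones.

**Theorem 6.1.** *For non-principal ultrafilters $\omega,\omega'$ on $\mathbb N$, the following are equivalent.*

1. *$\operatorname{Cone}_\omega(\Gamma)$ and $\operatorname{Cone}_{\omega'}(\Gamma)$ are homeomorphic.*
2. *$\operatorname{Cone}_\omega(\Gamma)$ and $\operatorname{Cone}_{\omega'}(\Gamma)$ are bi-Lipschitz homeomorphic.*
3. *The fields $\mathbb F_\omega$ and $\mathbb F_{\omega'}$ are isomorphic.*

The count of Robinson fields in [KSTT05] then gives our main result.

**Theorem 6.2.** *If CH fails, then $\Gamma$ has $2^{2^{\aleph_0}}$ asymptotic cones up to homeomorphism.*

This is the number of ultrafilters on $\mathbb N$, so it is as large as possible. It follows that the set-theoretic assumption in Cornulier's theorem is necessary already for polycyclic groups.

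**Corollary 6.3.** *The following are equivalent.*

1. *CH holds.*
2. *Every polycyclic group has a unique asymptotic cone up to bi-Lipschitz homeomorphism.*
3. *Every polycyclic group has a unique asymptotic cone up to homeomorphism.*

### 1.2 Rigidity of the space $\mathcal Y$

To a field $\mathbb F$ with a valuation onto $\mathbb R$ we associate a metric space $\mathcal Y(\mathbb F)$. It is a union of planes, glued together using two copies of the Heisenberg group over $\mathbb F$.

**Proposition 3.2.** *$\operatorname{Cone}_\omega(\Gamma)$ is bi-Lipschitz homeomorphic to $\mathcal Y(\mathbb F_\omega)$.*

The space $\mathcal Y(\mathbb F)$ is not a building, since every open set contains loops that cannot be contracted in the whole space. Thus the theorem of Kleiner and Leeb does not apply. We show that its conclusion holds nevertheless. The *standard maps* in the next statement are explicit algebraic maps, defined in Section 3.3.

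**Theorem 5.1.** *Let $\mathbb F,\mathbb F'$ be complete valued fields with value group $\mathbb R$. Every homeomorphism $\mathcal Y(\mathbb F)\to\mathcal Y(\mathbb F')$ is standard. In particular, it multiplies all distances by a constant, and it exists only if $\mathbb F\cong\mathbb F'$.*

The proof has three steps.

- There are two projections from $\mathcal Y(\mathbb F)$ to a one-dimensional space $\mathcal M$. We characterize their fibers topologically by comparing small loops at different points.
- Uniqueness of path lifting for these projections detects one family of lines in each plane. This forces a homeomorphism to be affine on the planes.
- Path components of sublevel sets recover the Heisenberg group, and with it the affine plane over $\mathbb F$.

The description of cones by Robinson fields goes back to [Tho02, KT04], and the use of the field as a topological invariant to [KSTT05]. Our first step is related to the rigidity of products of Menger curves [KKT80]. Its proof uses commutation relations between root groups in the manner of Abels [Abe87] and Cornulier and Tessera [CT13].

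## 2 Robinson fields and asymptotic cones

### 2.1 Valuations

In this paper, a *valued field* is a field $\mathbb F$ with a surjective map $\ell\colon\mathbb F\to\mathbb R\cup\{-\infty\}$ such that
$$
\ell(x)=-\infty\iff x=0,\qquad \ell(xy)=\ell(x)+\ell(y),\qquad \ell(x+y)\le\max\{\ell(x),\ell(y)\}.
$$
Thus $-\ell$ is a valuation with value group $\mathbb R$. The field is *complete* if the metric $e^{\ell(x-y)}$ is complete. For $s\in\mathbb R$ we have the additive subgroup
$$
O_s=\{x\in\mathbb F\colon \ell(x)\le s\}.
$$

### 2.2 Robinson fields

Let $\omega$ be a non-principal ultrafilter on $\mathbb N=\{1,2,\dots\}$. Let $\mathcal R$ be the ring of real sequences $(x_k)$ for which there is a constant $C$ with $|x_k|\le e^{Ck}$ for all $k$. Put
$$
\ell((x_k))=\lim\nolimits_\omega\tfrac1k\log|x_k|.
$$
The *Robinson field* is the quotient $\mathbb F_\omega=\mathcal R/\{\ell=-\infty\}$. It is a valued field and it is real closed, see [LR75, Chapter 3] or [KSTT05, Section 1]. The map $\ell$ is non-decreasing on positive elements.

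**Lemma 2.1.** *The field $\mathbb F_\omega$ is complete. For every field isomorphism $\theta\colon\mathbb F_\omega\to\mathbb F_{\omega'}$ there is a $\lambda>0$ with $\ell'\circ\theta=\lambda\ell$.*

*Proof.* After passing to a subsequence, a Cauchy sequence $(x^j)$ satisfies $\ell(x^{j+1}-x^j)<-j$. We may represent $x^{j+1}-x^j$ by a sequence $(d^j_k)$ with $|d^j_k|\le e^{-jk}$ for all $k$. Then $(x^1_k+\sum_jd^j_k)_k$ represents the limit.

An isomorphism of real closed fields preserves the order. A positive element $x$ satisfies $\ell(x)>0$ if and only if every element of the field is bounded by a power of $x$. Hence $\ell(x)$ and $\ell'(\theta(x))$ have the same sign. Therefore $\ell(x)\mapsto\ell'(\theta(x))$ is a well-defined, strictly increasing, additive map $\mathbb R\to\mathbb R$. Such a map is multiplication by some $\lambda>0$. ∎

We will use the following result.

**Theorem 2.2** ([KSTT05, Theorem 1.8]). *If CH fails, then there are $2^{2^{\aleph_0}}$ non-principal ultrafilters on $\mathbb N$ whose Robinson fields are pairwise non-isomorphic.*

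### 2.3 Asymptotic cones

Let $G$ be a compactly generated locally compact group with word length $|\cdot|$. The sequences $(g_k)$ in $G$ with $|g_k|=O(k)$ carry the pseudometric
$$
\lim\nolimits_\omega\tfrac1k|g_k^{-1}g_k'|.
$$
The associated metric space is $\operatorname{Cone}_\omega(G)$. The inclusion of a cocompact lattice is a quasi-isometry, so it induces a bi-Lipschitz homeomorphism of cones.

## 3 Definition of the space $\mathcal Y$

### 3.1 The Heisenberg group

For a commutative ring $R$, let $H(R)$ be the set $R^3$ with the group law
$$
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').
$$
Note that
$$
(x,y,z)=(0,0,z)(0,y,0)(x,0,0). \tag{3.1}
$$
Units $\alpha,\beta\in R$ define the automorphism $\delta_{\alpha,\beta}(x,y,z)=(\alpha x,\beta y,\alpha\beta z)$.

Now let $\mathbb F$ be a valued field, $H=H(\mathbb F)$ and $N=H\times H$. We write elements of $N$ as $n=(n_+,n_-)$ with $n_\pm=(x_\pm,y_\pm,z_\pm)$. Let $U_1,U_2,U_3<H$ be the $x$-, $y$- and $z$-axis. Their copies in the two factors of $N$ are the six *root groups* $U_i^\pm$. We denote by $\iota_i\colon\mathbb F^2\to U_i^+U_i^-$ the obvious isomorphisms. The group $Z=U_3^+U_3^-$ is central in $N$.

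We equip $\mathbb R^2$ with the maximum norm and the coordinatewise order. For $a=(s,t)\in\mathbb R^2$ and $r\ge0$, define the subgroups
$$
H_a=\{(x,y,z)\colon x\in O_s,\ y\in O_t,\ z\in O_{s+t}\},\qquad
N_a^r=H_{a+(r,r)}\times H_{-a+(r,r)},\qquad N_a=N_a^0.
$$
If $a\le b$, then $H_a\subseteq H_b$. Consequently
$$
N_b^r\subseteq N_a^{r+|a-b|}\qquad\text{for all }a,b\in\mathbb R^2. \tag{3.2}
$$

### 3.2 The metric

We define
$$
\mathcal Y=\mathcal Y(\mathbb F)=\coprod_{a\in\mathbb R^2}N/N_a .
$$
The point given by the coset $nN_a$ is denoted by $[n,a]$, and $a$ is called its *height*. The base point is $o=[1,0]$. Let
$$
d([n,a],[m,b])=\min\{r\ge|a-b|\colon n^{-1}m\in N_a^r\cap N_b^r\}.
$$
By (3.2), this does not depend on the representatives and satisfies the triangle inequality. It is symmetric and vanishes only on the diagonal, so $d$ is a metric.

The group $N$ acts isometrically on $\mathcal Y$ by left multiplication. For every $n\in N$, the map $a\mapsto[n,a]$ is an isometric embedding of $\mathbb R^2$, whose image we call the *flat of $n$*. A path is *polygonal* if it is a finite concatenation of straight segments in flats.

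**Lemma 3.1.** *Two points at distance $r$ are joined by a polygonal path of length at most $5r$.*

*Proof.* Let the points be $[n,a]$ and $[m,b]$, so that $n^{-1}m\in N_a^r$. Move in the flat of $n$ to height $a+(r,r)$. This point also lies in the flat of $(m_+,n_-)$. Move in that flat to height $a-(r,r)$. The new point lies in the flat of $m$, in which we move to height $b$. ∎

### 3.3 Standard maps

The automorphism $(x,y,z)\mapsto(y,x,xy-z)$ of $H$ sends $H_{(s,t)}$ onto $H_{(t,s)}$. Applying it to both factors of $N$ and exchanging $s$ and $t$ gives an isometric involution $\varsigma$ of $\mathcal Y$. A second isometric involution is
$$
\kappa[(n_+,n_-),a]=[(n_-,n_+),-a].
$$

Let $\mathbb F'$ be another valued field. Objects defined over $\mathbb F'$ carry a prime. Suppose we are given

- a number $\lambda>0$ and a vector $b=(b_1,b_2)\in\mathbb R^2$,
- field isomorphisms $\theta_\pm\colon\mathbb F\to\mathbb F'$ with $\ell'\circ\theta_\pm=\lambda\ell$,
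- elements $\alpha_\pm,\beta_\pm\in\mathbb F'$ with $\ell'(\alpha_\pm)=\pm b_1$ and $\ell'(\beta_\pm)=\pm b_2$.

Applying $\delta_{\alpha_\pm,\beta_\pm}\circ\theta_\pm$ to the two factors defines an isomorphism $\Theta\colon N\to N'$. It sends $N_a^r$ onto $(N')_{\lambda a+b}^{\lambda r}$. Hence for every $g\in N'$, the map
$$
[n,a]\mapsto[g\,\Theta(n),\lambda a+b] \tag{3.3}
$$
is a bijection $\mathcal Y\to\mathcal Y'$ that multiplies distances by $\lambda$. A map is *standard* if it is of the form (3.3), possibly followed by $\varsigma'$, $\kappa'$ or both.

### 3.4 The cones of $\Gamma$

**Proposition 3.2.** *$\operatorname{Cone}_\omega(\Gamma)$ is bi-Lipschitz homeomorphic to $\mathcal Y(\mathbb F_\omega)$.*

*Proof.* Let $G=(H(\mathbb R)\times H(\mathbb R))\rtimes\mathbb R^2$, where $(s,t)$ acts by $\delta_{e^s,e^t}$ on the first factor and by its inverse on the second. We have $\Gamma=H(\mathbb Z[\sqrt2])\rtimes\mathbb Z^2$, where $(i,j)$ acts by $\delta_{\varepsilon^i,\varepsilon^j}$. Galois conjugation satisfies $\bar\varepsilon=\varepsilon^{-1}$, and $x\mapsto(x,\bar x)$ embeds $\mathbb Z[\sqrt2]$ as a lattice in $\mathbb R^2$. Thus
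$$
(n,(i,j))\mapsto\big((n,\bar n),(i\log\varepsilon,j\log\varepsilon)\big)
$$
embeds $\Gamma$ as a cocompact lattice in $G$, and it suffices to consider $\operatorname{Cone}_\omega(G)$.

Write $g\in G$ as $g=na$ with $n\in H(\mathbb R)^2$ and $a\in\mathbb R^2$. Let $\|n\|$ be the largest absolute value of the six coordinates of $n$. We claim that, up to multiplicative and additive constants, the word length of $g$ is
$$
L(g)=|a|+\log(1+\|n\|).
$$
For the lower bound, view $G$ as a group of pairs of triangular matrices. The entries of $g$ and $g^{-1}$ grow at most exponentially in the word length. For the upper bound, write $n$ as a product of six elements of root groups, using (3.1). Each of them is conjugate to an element of norm at most $1$ by an element of $\mathbb R^2$ of norm at most $\log(1+\|n\|)$. This proves the claim.

It follows that a sequence $g_k=n_ka_k$ has word length $O(k)$ if and only if $|a_k|=O(k)$ and the coordinates of $(n_k)$ lie in $\mathcal R$. Such a sequence defines an element $n\in H(\mathbb F_\omega)^2$ and a vector $a=(s,t)=\lim_\omega a_k/k$. This gives a point $[n,a]\in\mathcal Y(\mathbb F_\omega)$, and every point arises in this way.

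Let $(g_k')$ be a second sequence, defining the point $[m,b]$. Denote the coordinates of $n^{-1}m$ by $x_\pm,y_\pm,z_\pm$. Then
$$
\lim\nolimits_\omega\tfrac1kL(g_k^{-1}g_k')=|a-b|+\mu,\qquad
\mu=\max\{0,\ \ell(x_\pm)\mp s,\ \ell(y_\pm)\mp t,\ \ell(z_\pm)\mp(s+t)\}.
$$
We have $n^{-1}m\in N_a^\mu$, and $n^{-1}m\in N_a^r$ implies $\mu\le2r$. With (3.2) we obtain
$$
d([n,a],[m,b])\le|a-b|+\mu\le3\,d([n,a],[m,b]).
$$
Hence $(g_k)\mapsto[n,a]$ descends to a bi-Lipschitz bijection. ∎

## 4 Loops in $\mathcal Y$

Let $S^1=\mathbb R/\mathbb Z$. We call two loops $c,c'$ in a topological space *equivalent*, and write $c\sim c'$, if
$$
\deg(u\circ c)=\deg(u\circ c')
$$
for every continuous map $u$ from the whole space to $S^1$. A loop is *essential* if it is not equivalent to a constant loop. Both notions are preserved by homeomorphisms.

### 4.1 The space $\mathcal M$

Let $L_s^r=O_{s+r}\times O_{-s+r}\subseteq\mathbb F^2$ and $L_s=L_s^0$. In analogy with $\mathcal Y$, we define the metric space
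$$
\mathcal M=\coprod_{s\in\mathbb R}\mathbb F^2/L_s,\qquad
d([\xi,s],[\xi',s'])=\min\{r\ge|s-s'|\colon\xi'-\xi\in L_s^r\cap L_{s'}^r\}.
$$
Let $h[\xi,s]=s$. The *line of $\xi$* is the isometrically embedded line $s\mapsto[\xi,s]$.

Over a Robinson field, $\mathcal M$ is the cone of $\operatorname{SOL}$, see [Cor08]. Burillo [Bur99] showed that this cone is one-dimensional and contains small circles. We give direct proofs of the statements we need.

**Lemma 4.1.** *Let $C\subseteq\mathcal M$ be compact. Every continuous map $u\colon C\to S^1$ is homotopic to the restriction of a continuous map $\mathcal M\to S^1$.*

*Proof.* Choose $r>0$ such that $u$ varies by less than $1/8$ on subsets of $C$ of diameter at most $2r$. For $k\in\mathbb Z$ and $\xi\in\mathbb F^2$, let
$$
W(k,\xi)=\{[\xi',s]\colon|s-kr|<r,\ \xi'-\xi\in L_{kr}^r\}.
$$
These sets are open and have diameter at most $2r$. For fixed $k$ they partition $\{|h-kr|<r\}$. For each such set $W$ choose $c_W\in S^1$, with $c_W\in u(W\cap C)$ whenever $W$ meets $C$. For each intersecting pair $W=W(k,\xi)$, $W'=W(k+1,\xi')$ choose a shortest arc $\gamma_{W,W'}\colon[0,1]\to S^1$ from $c_W$ to $c_{W'}$, parametrized at constant speed.

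Let $p\in\mathcal M$, and write $h(p)=(k+\tau)r$ with $0\le\tau<1$. If $\tau=0$, then $p$ lies in exactly one set $W$, and we put $\tilde u(p)=c_W$. Otherwise $p$ lies in exactly two sets $W,W'$, and we put $\tilde u(p)=\gamma_{W,W'}(\tau)$.

The map $\tilde u$ is continuous on the open sets $W\cap W'$. On $W=W(k,\xi)$ its distance from $c_W$ is at most $|h-kr|/r$, so it is also continuous at the remaining points. If $p\in C$, then $c_W$ lies within $1/8$ of $u(p)$ for every $W$ containing $p$, and hence so does $\tilde u(p)$. Thus $\tilde u|_C$ is homotopic to $u$. ∎

**Corollary 4.2.**

(a) *Every non-empty open subset of $\mathcal M$ contains an essential loop.*

(b) *If $c,c'$ are loops in $\mathcal M$ with disjoint images and $c$ is essential, then $c\not\sim c'$.*

*Proof.* (a) Given $[\xi,s]$ and $r>0$, choose $x_\pm\in\mathbb F$ with $\ell(x_\pm)=\pm s+r$. Consider the segments above $[s-r,s+r]$ in the lines of
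$$
\xi,\qquad\xi+(x_+,0),\qquad\xi+(x_+,x_-),\qquad\xi+(0,x_-).
$$
Cyclically consecutive segments meet exactly in one endpoint, alternately at height $s+r$ and $s-r$. The other two pairs are disjoint. So the segments form an embedded circle of length $8r$ through $[\xi,s]$. Lemma 4.1, applied to a homeomorphism from this circle to $S^1$, shows that it is essential.

(b) Choose $u$ with $\deg(u\circ c)\ne0$. Apply Lemma 4.1 to the map that equals $u$ on the image of $c$ and is constant on the image of $c'$. ∎

### 4.2 Projections and sections

For $n\in N$ let $\xi_1(n)=(x_+,x_-)$ and $\xi_2(n)=(y_+,y_-)$. These are homomorphisms $N\to\mathbb F^2$. They induce $1$-Lipschitz maps $\operatorname{pr}_1,\operatorname{pr}_2\colon\mathcal Y\to\mathcal M$,
$$
\operatorname{pr}_1[n,(s,t)]=[\xi_1(n),s],\qquad\operatorname{pr}_2[n,(s,t)]=[\xi_2(n),t].
$$
The map $\operatorname{pr}=(\operatorname{pr}_1,\operatorname{pr}_2)\colon\mathcal Y\to\mathcal M\times\mathcal M$ is surjective.

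For a point $p=[n,(s_0,t_0)]$, we choose the representative $n$ and define
$$
\sigma_{1,p}\colon\mathcal M\to\mathcal Y,\qquad[\xi,s]\mapsto[n\,\iota_1(\xi-\xi_1(n)),(s,t_0)].
$$
This is an isometric section of $\operatorname{pr}_1$ that passes through $p$, and $\operatorname{pr}_2\circ\,\sigma_{1,p}$ is constant. We define $\sigma_{2,p}$ in the same way. For $p=o$ and $n=1$ we write $\sigma_1$ and $\sigma_2$.

### 4.3 Decomposition of loops

The next result shows that the third coordinate of the Heisenberg group creates no new polygonal loops.

**Proposition 4.3.** *Every polygonal loop based at $o$ is homotopic to a concatenation $c_1*c_2$, where $c_i$ is a loop in $\sigma_i(\mathcal M)$.*

*Proof.* Let $\tilde N$ be the group of pairs $(g,\gamma)$, where $g\in N$ and $\gamma$ is a homotopy class of paths from $o$ to $go$. The product is
$$
(g,\gamma)(g',\gamma')=(gg',\gamma*g\gamma').
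$$
The kernel of $\tilde N\to N$ is $\pi_1(\mathcal Y,o)$.

Let $e_a$ be the segment from $o$ to $[1,a]$ in the flat of $1$, and let $\bar e_a$ be its reverse. An element $g\in N_a$ fixes $[1,a]$, so it has the lift
$$
\hat g=(g,\ e_a*g\bar e_a)\in\tilde N.
$$
The map $g\mapsto\hat g$ is a homomorphism on $N_a$. The lift does not depend on $a$. Indeed, the set $\{a\colon g\in N_a\}$ is convex, and moving $a$ inside it gives a homotopy.

Every finite subset of $H\times1$ lies in some $N_a$, and the same holds for $1\times H$. Hence $g\mapsto\hat g$ is a homomorphism on each of the two factors of $N$. Let $\hat U_i^\pm$ be the lifts of the root groups, and let $E<\tilde N$ be the group they generate. By (3.1), $E$ contains the lift of every $N_a$.

We claim that $E$ contains the class of every polygonal loop $c$ based at $o$. Suppose that the $j$-th segment of $c$ runs in the flat of $n_j$ from height $a_{j-1}$ to height $a_j$, for $1\le j\le k$. Here $a_0=a_k=0$. Put $n_0=n_{k+1}=1$. Then $g_j=n_j^{-1}n_{j+1}$ lies in $N_{a_j}$ for $0\le j\le k$. Inside its flat, the $j$-th segment is homotopic to $n_j\bar e_{a_{j-1}}*n_je_{a_j}$. Therefore
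$$
(1,c)=\hat g_0\hat g_1\cdots\hat g_k\in E.
$$

Next we determine some relations in $E$. The condition for an element of $U_1^\pm$, $U_2^\pm$ or $U_3^\pm$ to lie in $N_{(s,t)}$ is a single inequality in $s$, $t$ or $s+t$, respectively. These three linear forms are pairwise independent. So for $i\ne j$, any $g\in U_i^+$ and $g'\in U_j^-$ lie in a common $N_a$. Since they commute, we obtain
$$
[\hat U_i^+,\hat U_j^-]=1\qquad\text{for }i\ne j. \tag{4.1}
$$
Every element of $\hat U_3^+$ is a commutator of elements of $\hat U_1^+$ and $\hat U_2^+$. Thus (4.1) also implies $[\hat U_3^+,\hat U_3^-]=1$. It follows that $\hat Z=\hat U_3^+\hat U_3^-$ is a central subgroup of $E$, which maps isomorphically onto $Z$.

Let $E_i=\langle\hat U_i^+,\hat U_i^-\rangle$ for $i=1,2$. By (4.1) and the relations in $H$, the groups $E_1$ and $E_2$ commute modulo $\hat Z$. Hence $E=E_1E_2\hat Z$, and we can write $(1,c)=v_1v_2\hat z$ with $v_i\in E_i$ and $z\in Z$.

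The image of $v_i$ in $N$ lies in $U_i^+U_i^-$. Applying $\xi_1$ and $\xi_2$ shows that both images are trivial, and then $z=1$ as well. So $v_1,v_2\in\pi_1(\mathcal Y,o)$ and $(1,c)=v_1v_2$.

Finally, the lift of an element of $U_1^\pm$ can be computed with a height of the form $(s,0)$. It is therefore represented by a path in $\sigma_1(\mathcal M)$. This set is invariant under $U_1^+U_1^-$, so $v_1$ is represented by a loop in $\sigma_1(\mathcal M)$. The same argument applies to $v_2$. ∎

**Corollary 4.4.** *Two loops $c,c'$ in $\mathcal Y$ are equivalent if and only if $\operatorname{pr}_i\circ\,c\sim\operatorname{pr}_i\circ\,c'$ for $i=1,2$.*

*Proof.* Continuous maps preserve equivalence, which gives one direction. For the other, let $u\colon\mathcal Y\to S^1$ be continuous and put
$$
w=u-u\circ\sigma_1\circ\operatorname{pr}_1-u\circ\sigma_2\circ\operatorname{pr}_2.
$$
It suffices to show that $w$ has degree zero on every loop.

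The map $w$ is constant on $\sigma_1(\mathcal M)$ and on $\sigma_2(\mathcal M)$. By Proposition 4.3, it has degree zero on polygonal loops based at $o$. Every point is joined to $o$ by a polygonal path, so the same holds for all polygonal loops.

By Lemma 3.1, an arbitrary loop $c$ is a uniform limit of polygonal loops $c_k$. Since $w$ is continuous and the image of $c$ is compact, $w\circ c_k$ converges uniformly to $w\circ c$. Hence $\deg(w\circ c)=0$. ∎

## 5 Topological rigidity of $\mathcal Y$

In this section we prove the following theorem.

**Theorem 5.1.** *Let $\mathbb F,\mathbb F'$ be complete valued fields with value group $\mathbb R$. Every homeomorphism $\mathcal Y(\mathbb F)\to\mathcal Y(\mathbb F')$ is standard. In particular, it multiplies all distances by a constant, and it exists only if $\mathbb F\cong\mathbb F'$.*

We fix a homeomorphism $\Phi\colon\mathcal Y\to\mathcal Y'$. We recover the projections in Section 5.1, the height in Section 5.2 and the field in Section 5.3. Completeness is used only in the last step.

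### 5.1 The projections

We call two points $p,q\in\mathcal Y$ *linked* if for all neighborhoods $V$ of $p$ and $W$ of $q$ there are essential loops $c$ in $V$ and $c'$ in $W$ with $c\sim c'$. Here essentiality and equivalence refer to the whole space $\mathcal Y$.

**Lemma 5.2.** *Two points $p,q$ are linked if and only if $\operatorname{pr}_1(p)=\operatorname{pr}_1(q)$ or $\operatorname{pr}_2(p)=\operatorname{pr}_2(q)$.*

*Proof.* Suppose that $\operatorname{pr}_i(p)=\operatorname{pr}_i(q)$. By Corollary 4.2(a), there is an essential loop $e$ in an arbitrarily small neighborhood of this point. The loops $\sigma_{i,p}\circ e$ and $\sigma_{i,q}\circ e$ are close to $p$ and $q$, respectively. Both project to $e$ under $\operatorname{pr}_i$ and to constant loops under the other projection. By Corollary 4.4 they are essential and equivalent.

Now suppose that both projections separate $p$ from $q$. Choose $V$ and $W$ with $\operatorname{pr}_i(V)\cap\operatorname{pr}_i(W)=\emptyset$ for $i=1,2$. Let $c$ be an essential loop in $V$ and let $c'$ be a loop in $W$. By Corollary 4.4, $\operatorname{pr}_i\circ\,c$ is essential for some $i$. By Corollary 4.2(b), it is not equivalent to $\operatorname{pr}_i\circ\,c'$. Thus $c\not\sim c'$. ∎

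**Proposition 5.3.** *After possibly replacing $\Phi$ by $\varsigma'\circ\Phi$, there are continuous bijections $f_1,f_2\colon\mathcal M\to\mathcal M'$ with*
$$
\operatorname{pr}_i'\circ\,\Phi=f_i\circ\operatorname{pr}_i\qquad\text{for }i=1,2.
$$

*Proof.* Let $S\subseteq\mathcal Y$ be a set of pairwise linked points that is not contained in a fiber of $\operatorname{pr}_1$. Choose $p,q\in S$ with $\operatorname{pr}_1(p)\ne\operatorname{pr}_1(q)$. Then $\operatorname{pr}_2(p)=\operatorname{pr}_2(q)$ by Lemma 5.2. Every point of $S$ is separated by $\operatorname{pr}_1$ from $p$ or from $q$, so it lies in this same fiber of $\operatorname{pr}_2$.

Since $\operatorname{pr}$ is surjective, no fiber contains a different fiber. Hence the maximal sets of pairwise linked points are exactly the fibers of $\operatorname{pr}_1$ and of $\operatorname{pr}_2$. Moreover, two distinct fibers are disjoint if and only if they belong to the same projection.

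Being linked is a topological property, so $\Phi$ either preserves or exchanges the two families of fibers. The involution $\varsigma'$ exchanges them, so we may assume that $\Phi$ preserves them. This gives the bijections $f_i$. They are continuous because $f_i=\operatorname{pr}_i'\circ\,\Phi\circ\sigma_i$. ∎

From now on we assume that $\Phi$ is as in Proposition 5.3.

### 5.2 The height

Let $\eta[n,(s,t)]=s+t$. We call a path $c\colon[0,1]\to\mathcal Y$ *rigid* if it has the following property: whenever $c'$ is a path with $\operatorname{pr}\circ\,c'=\operatorname{pr}\circ\,c$ and $c'(\tau_0)=c(\tau_0)$ for some $\tau_0$, then $c'=c$. By Proposition 5.3, $\Phi$ sends rigid paths to rigid paths.

**Lemma 5.4.** *A path $c$ is rigid if and only if $\eta\circ c$ is constant.*

*Proof.* We identify $Z$ with $\mathbb F^2$ by $\iota_3$. Then
$$
Z\cap N_{(s,t)}^r=L_{s+t}^{2r}.
$$
Since $Z$ is central, the stabilizer of a point $p$ in $Z$ is $L_{\eta(p)}$. If $z\in Z$ moves $p$ by at most $r$, then $z\in L_{\eta(p)}^{2r}$. By (3.1), the fibers of $\operatorname{pr}$ are the orbits of $Z$.

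Suppose that $\eta(c(\tau_0))>\eta(c(\tau_1))$. Choose $z=(z_+,0)$ with $\ell(z_+)=\eta(c(\tau_0))$. The path $zc$ has the same projection as $c$. It agrees with $c$ at $\tau_0$ but not at $\tau_1$, so $c$ is not rigid.

Now suppose that $\eta\circ c$ has the constant value $\eta_0$, and let $c'$ be as in the definition. Write $c'(\tau)=z(\tau)c(\tau)$ with $z(\tau)\in Z$ and $z(\tau_0)=0$. Fix $r>0$. If $\tau$ and $\tau'$ are close enough, then
$$
d\big(z(\tau)c(\tau),z(\tau')c(\tau)\big)\le d(c'(\tau),c'(\tau'))+d(c(\tau'),c(\tau))\le r,
$$
and hence $z(\tau)-z(\tau')\in L_{\eta_0}^{2r}$. So the class of $z(\tau)$ modulo $L_{\eta_0}^{2r}$ is locally constant, and therefore zero. As $r$ is arbitrary, $z(\tau)\in L_{\eta_0}$ for all $\tau$. This means that $c'=c$. ∎

**Proposition 5.5.** *There are $\lambda\ne0$ and $b\in\mathbb R^2$ such that $\Phi$ sends every point of height $a$ to a point of height $\lambda a+b$.*

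*Proof.* For $\xi,\zeta\in\mathbb F^2$, consider the continuous functions
$$
\varphi_\xi(s)=h'(f_1[\xi,s]),\qquad\psi_\zeta(t)=h'(f_2[\zeta,t]).
$$
Choose $n\in N$ with $\xi_1(n)=\xi$ and $\xi_2(n)=\zeta$. Then $\Phi[n,(s,t)]$ has height $(\varphi_\xi(s),\psi_\zeta(t))$.

By Lemma 5.4, the segment from $(s+r,t)$ to $(s,t+r)$ in the flat of $n$ is rigid. Its image is then rigid as well, so $\eta'$ takes the same value at both endpoints of the image. This gives
$$
\varphi_\xi(s+r)-\varphi_\xi(s)=\psi_\zeta(t+r)-\psi_\zeta(t)
$$
for all $r,s,t\in\mathbb R$ and all $\xi,\zeta\in\mathbb F^2$. Hence both sides depend only on $r$. Their common value is additive and continuous in $r$, so it equals $\lambda r$ for some $\lambda\in\mathbb R$. We obtain $\varphi_\xi(s)=\lambda s+\varphi_\xi(0)$.

If $\xi$ and $\xi'$ differ in only one coordinate, then their lines meet, and so $\varphi_\xi(0)=\varphi_{\xi'}(0)$. Thus $\varphi_\xi(0)$ does not depend on $\xi$. Likewise $\psi_\zeta(0)$ does not depend on $\zeta$. Finally, $\lambda\ne0$ since $\Phi$ is surjective. ∎

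After possibly replacing $\Phi$ by $\kappa'\circ\Phi$, we may assume that $\lambda>0$. We write $A(a)=\lambda a+b$.

### 5.3 The field

Let $\mathcal Y_{\le a}$ be the set of points of height at most $a$. For a point $[n,a_1]$ of this set, the coset $n_+H_a$ is well defined, since $H_{a_1}\subseteq H_a$.

**Lemma 5.6.** *Two points $[n,a_1]$ and $[m,a_2]$ of $\mathcal Y_{\le a}$ lie in the same path component of $\mathcal Y_{\le a}$ if and only if $n_+H_a=m_+H_a$.*

*Proof.* If the two points have distance at most $r$, then
$$
n_+^{-1}m_+\in H_{a_1+(r,r)}\subseteq H_{a+(r,r)}.
$$
So for every $r>0$, the coset $n_+H_{a+(r,r)}$ is locally constant on $\mathcal Y_{\le a}$, and hence constant along paths. Since $\bigcap_{r>0}H_{a+(r,r)}=H_a$, the coset $n_+H_a$ is constant along paths.

Conversely, suppose that $n_+H_a=m_+H_a$. Move in the flat of $n$ from height $a_1$ to height $a$. This point lies in the flat of $(m_+,n_-)$. Move in that flat to height $a-(R,R)$, where $R\ge0$ is so large that $n_-^{-1}m_-\in H_{-a+(R,R)}$. We are now in the flat of $m$ and move to height $a_2$. The whole path stays in $\mathcal Y_{\le a}$. ∎

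**Lemma 5.7.** *There is a bijection $\Psi\colon H\to H'$ with the following properties.*

(a) *For all $g,g'\in H$ and $a\in\mathbb R^2$, we have $g^{-1}g'\in H_a$ if and only if $\Psi(g)^{-1}\Psi(g')\in H'_{A(a)}$.*

(b) *If $\Phi[n,a]=[m,A(a)]$, then $m_+H'_{A(a)}=\Psi(n_+)H'_{A(a)}$.*

*Proof.* Since $\lambda>0$, the map $\Phi$ restricts to homeomorphisms $\mathcal Y_{\le a}\to\mathcal Y'_{\le A(a)}$. By Lemma 5.6, these induce bijections
$$
\Phi_a\colon H/H_a\to H'/H'_{A(a)}.
$$
They are compatible with the projections $H/H_a\to H/H_{\tilde a}$ for $a\le\tilde a$.

We claim that the natural map $H\to\varprojlim H/H_a$ is a bijection. It is injective because $\bigcap_aH_a=1$. For surjectivity, it suffices to consider a decreasing sequence of cosets $g_kH_{(-k,-k)}$. Write $g_k=(x_k,y_k,z_k)$. The group law gives
$$
x_{k+1}-x_k\in O_{-k},\qquad y_{k+1}-y_k\in O_{-k},\qquad z_{k+1}-z_k\in O_{-2k}+x_kO_{-k}.
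$$
Thus $(x_k)$ and $(y_k)$ are Cauchy sequences. In particular $(x_k)$ is bounded, so $(z_k)$ is Cauchy as well. By completeness $(g_k)$ converges, and the limit lies in every coset because the cosets are closed. This proves the claim, which also holds for $H'$.

The maps $\Phi_a$ therefore induce a bijection $\Psi\colon H\to H'$ with $\Phi_a(gH_a)=\Psi(g)H'_{A(a)}$ for all $g$ and $a$. Both properties follow. ∎

We use the fundamental theorem of affine geometry in the following form [Ber87, Theorem 2.6.3]. If $\mathbb F,\mathbb F'$ are infinite fields, then every bijection $\mathbb F^2\to(\mathbb F')^2$ that fixes the origin and sends lines onto lines is semilinear with respect to a field isomorphism $\mathbb F\to\mathbb F'$.

**Proposition 5.8.** *There are a field isomorphism $\theta\colon\mathbb F\to\mathbb F'$ and elements $\alpha,\beta\in\mathbb F'$ such that*
$$
\Psi(g)=\Psi(1)\cdot\delta_{\alpha,\beta}(\theta(g))\qquad\text{for all }g\in H.
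$$
*Moreover $\ell'\circ\theta=\lambda\ell$ and $(\ell'(\alpha),\ell'(\beta))=b$.*

*Proof.* The bijection $\Psi_0=\Psi(1)^{-1}\Psi$ fixes the identity and still satisfies Lemma 5.7(a). We have
$$
U_1=\bigcup_s\bigcap_tH_{(s,t)},\qquad U_2=\bigcup_t\bigcap_sH_{(s,t)}.
$$
Hence $\Psi_0$ sends left cosets of $U_i$ onto left cosets of $U_i'$ for $i=1,2$.

We view $(x,y,z)\in H$ as the flag in $\mathbb F^2$ consisting of the point $(y,z)$ and the line of slope $x$ through it. Since
$$
(x,y,z)(x',0,0)=(x+x',y,z),\qquad(x,y,z)(0,y',0)=(x,y+y',z+xy'),
$$
the cosets of $U_1$ correspond to points and the cosets of $U_2$ correspond to non-vertical lines. A point lies on a line exactly when the two cosets meet.

Thus $\Psi_0$ induces a bijection $\mathbb F^2\to(\mathbb F')^2$ under which the non-vertical lines of the two planes correspond to each other. Two distinct points lie on a vertical line if and only if no non-vertical line joins them. So vertical lines are also sent onto vertical lines.

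Since $\Psi_0(1)=1$, this bijection fixes the origin and preserves both coordinate axes. By the fundamental theorem, it has the form
$$
(y,z)\mapsto(\beta\,\theta(y),\ \alpha\beta\,\theta(z))
$$
for a field isomorphism $\theta$ and non-zero $\alpha,\beta\in\mathbb F'$. It sends lines of slope $x$ to lines of slope $\alpha\theta(x)$. Hence $\Psi_0=\delta_{\alpha,\beta}\circ\theta$.

Applying Lemma 5.7(a) to $g=1$ and $g'=(x,0,0)$ gives $\ell'(\alpha\theta(x))=\lambda\ell(x)+b_1$. Taking $x=1$ shows $\ell'(\alpha)=b_1$, and then $\ell'\circ\theta=\lambda\ell$. In the same way, $g'=(0,1,0)$ gives $\ell'(\beta)=b_2$. ∎

*Proof of Theorem 5.1.* We have composed $\Phi$ with $\varsigma'$ and $\kappa'$ as needed, so that it acts on heights by $a\mapsto\lambda a+b$ with $\lambda>0$. Lemma 5.7 and Proposition 5.8 use only this property. They provide a map $\Psi_+=\Psi$.

The homeomorphism $\kappa'\circ\Phi\circ\kappa$ acts on heights by $a\mapsto\lambda a-b$. The same two results provide a map $\Psi_-$ for it, with $-b$ in place of $b$. A point $[m,a']\in\mathcal Y'$ is determined by $a'$ and the two cosets $m_\pm H'_{\pm a'}$. So Lemma 5.7(b) gives
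$$
\Phi[n,a]=\big[(\Psi_+(n_+),\Psi_-(n_-)),\ \lambda a+b\big].
$$
By Proposition 5.8, this map is of the form (3.3). ∎

## 6 Counting asymptotic cones

**Theorem 6.1.** *For non-principal ultrafilters $\omega,\omega'$ on $\mathbb N$, the following are equivalent.*

1. *$\operatorname{Cone}_\omega(\Gamma)$ and $\operatorname{Cone}_{\omega'}(\Gamma)$ are homeomorphic.*
2. *$\operatorname{Cone}_\omega(\Gamma)$ and $\operatorname{Cone}_{\omega'}(\Gamma)$ are bi-Lipschitz homeomorphic.*
3. *The fields $\mathbb F_\omega$ and $\mathbb F_{\omega'}$ are isomorphic.*

*Proof.* By Proposition 3.2, we may replace the cones by $\mathcal Y(\mathbb F_\omega)$ and $\mathcal Y(\mathbb F_{\omega'})$. The fields are complete by Lemma 2.1, so (1) implies (3) by Theorem 5.1.

Assume (3), and let $\theta$ be an isomorphism. By Lemma 2.1, we can take $\theta_\pm=\theta$, $\alpha_\pm=\beta_\pm=1$ and $b=0$ in (3.3). The resulting map is bi-Lipschitz, which gives (2). Clearly (2) implies (1). ∎

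**Theorem 6.2.** *If CH fails, then $\Gamma$ has $2^{2^{\aleph_0}}$ asymptotic cones up to homeomorphism.*

*Proof.* The lower bound follows from Theorems 6.1 and 2.2. The upper bound is the number of ultrafilters on $\mathbb N$. ∎

**Corollary 6.3.** *The following are equivalent.*

1. *CH holds.*
2. *Every polycyclic group has a unique asymptotic cone up to bi-Lipschitz homeomorphism.*
3. *Every polycyclic group has a unique asymptotic cone up to homeomorphism.*

*Proof.* A polycyclic group has a subgroup of finite index that is a cocompact lattice in a simply connected solvable Lie group [Rag72, Theorems 3.1 and 4.28]. Under CH, all asymptotic cones of a connected Lie group are bi-Lipschitz homeomorphic [Cor14, Corollaire 1.9]. Hence (1) implies (2). Clearly (2) implies (3), and (3) implies (1) by Theorem 6.2. ∎

### 6.1 Beyond quadratic fields

The proof uses two features of $\Gamma$. The first is that the Heisenberg group is not abelian. Its commutator carries the multiplication of the field, and it is also needed in Proposition 4.3.

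The second is that $\mathbb Q(\sqrt2)$ has exactly two real places. The root groups $U_i^+$ and $U_i^-$ therefore fix half-planes that face in opposite directions, and this produces the small loops of Corollary 4.2. For a totally real field of higher degree the weights are no longer opposite, and our argument does not apply.

**Question 6.4.** *Let $\mathcal O$ be the ring of integers of a totally real number field of degree at least three. Does the topology, or the bi-Lipschitz type, of an asymptotic cone of the upper triangular subgroup of $\operatorname{SL}_3(\mathcal O)$ determine the Robinson field?*
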